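\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jp}{\mathrm{j}}
\newcommand{\df}{\mathrm{df}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Heat trace of domains with BV normal]{The third term of the heat trace for convex domains and domains with BV normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet and Neumann heat traces of a bounded Lipschitz domain in $\R^d$ whose normal has bounded variation. Every bounded convex domain is of this kind. We obtain a three-term asymptotic formula as $t\downarrow0$, in which the third coefficient is given explicitly by the mean curvature measure and the dihedral angles. For convex domains we also bound the two-term remainder, with the optimal power of $t$ and a constant depending only on $d$.
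\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with Lipschitz boundary and inward unit normal $\nu$. We impose either the Dirichlet or the Neumann condition on $\partial\Omega$, and put $\sigma=-1$ in the first case and $\sigma=1$ in the second. Let $p_\Omega(t;x,y)$ be the kernel of the heat semigroup $e^{t\Delta}$, and let $\lambda_j$ be the eigenvalues of $-\Delta$. The heat trace of $\Omega$ is
\[
Z_\Omega(t):=\sum_j e^{-t\lambda_j}=\int_\Omega p_\Omega(t;x,x)\,dx .
\]
We write $|\Omega|$ for volume, $\Ha^k$ for Hausdorff measure and $|\partial\Omega|=\Ha^{d-1}(\partial\Omega)$. This paper concerns the existence and the value of the coefficient $A(\Omega)$ in
\begin{equation}\label{three}
(4\pi t)^{d/2}Z_\Omega(t)=|\Omega|+\sigma\frac{\sqrt{\pi t}}2\,|\partial\Omega|+A(\Omega)\,t+o(t),\qquad t\downarrow0 .
\end{equation}
The question goes back to Pleijel \cite{P54} and to Kac \cite{K66}, who predicted the planar coefficient by a formal passage to the limit from polygons. We first recall what is known.

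In \cite{MS67}, McKean and Singer treat smooth boundaries. They prove \eqref{three} with
\[
A(\Omega)=\frac13\int_{\partial\Omega}H\,d\Ha^{d-1},
\]
where $H$ is the sum of the principal curvatures, positive for a ball. A version with a test function is in \cite{BG90}.

In \cite{vdBS88}, van den Berg and Srisatkunarajah treat polygons with the Dirichlet condition. Here
\[
A(\Omega)=\sum_\gamma\frac{\pi^2-\gamma^2}{6\gamma},
\]
where $\gamma$ runs over the interior angles. This constant was found by Fedosov, who also studied polyhedra \cite{F64}, and by Ray (see \cite{MS67}). For curvilinear polygons and the Neumann condition see \cite{LR16,NRS19,M26}. The coefficient jumps when a corner is rounded off \cite{MR15}, so these formulae cannot be carried over to other domains by continuity.

In \cite{B93}, Brown treats arbitrary Lipschitz domains and obtains the first two terms of \eqref{three}, with remainder $o(\sqrt t)$. In \cite{FL26}, Frank and Larson treat convex domains with the Neumann condition. They improve this remainder by a power of $t$, uniformly in the domain, but do not reach the order $t$ of the third term. As far as we know, it has been open whether \eqref{three} holds for every convex domain, for either boundary condition and even for $d=2$.

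We prove \eqref{three} whenever the curvature of the boundary is a finite measure. To make this precise, write $x=(x',x_d)$ and $\Omega_f:=\{x:x_d>f(x')\}$. We say that $\Omega$ has \emph{BV normal} if every boundary point has a neighbourhood in which, after a rigid motion, $\Omega$ coincides with $\Omega_f$ for a compactly supported Lipschitz function $f$ with $\nabla f\in BV(\R^{d-1})$. Convex domains, $C^{1,1}$ domains and Lipschitz polyhedra have BV normal. So does any domain whose boundary is locally the graph of a difference of convex functions.

By the structure theory of BV functions \cite[\S\S3.7, 3.9]{AFP}, the measure $D^2f$ is the sum of two parts, which give two kinds of curvature.
\begin{enumerate}[label=(\roman*)]
\item The jump part is $D^2_\jp f=(\xi^+-\xi^-)\otimes e\;\Ha^{d-2}|_S$. The set $S$ is countably rectifiable. At a point of $S$, the gradient $\nabla f$ has distinct approximate limits $\xi^\pm$ on the two sides of a hyperplane with unit normal $e$. We call the part $\Sigma$ of $\partial\Omega$ lying over $S$ the \emph{edge set}. At a point of $\Sigma$ the blow-up of $\Omega$ is a wedge, whose interior angle we denote by $\gamma\in(0,2\pi)$.
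\item The diffuse part $D^2_\df f$ consists of the absolutely continuous and Cantor parts. It vanishes on sets of $\sigma$-finite $\Ha^{d-2}$ measure, and $\nabla f$ has an approximate limit $\widetilde\nabla f$ at $|D^2_\df f|$-almost every point. The \emph{diffuse mean curvature} $\mathsf H$ is the lift to $\partial\Omega$ of the measure
\[
m(\widetilde\nabla f):D^2_\df f,\qquad m(\xi):=I-\frac{\xi\otimes\xi}{1+|\xi|^2},
\]
where the colon is the scalar product of matrices. For smooth $f$ it equals $H\,d\Ha^{d-1}$.
\end{enumerate}
It will follow from the proof that the two terms of \eqref{A} below do not depend on the charts.

\begin{thm}\label{main}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with BV normal. Then \eqref{three} holds for both boundary conditions, with
\begin{equation}\label{A}
A(\Omega)=\frac13\,\mathsf H(\partial\Omega)+\int_\Sigma\frac{\pi^2-\gamma^2}{6\gamma}\,d\Ha^{d-2}.
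\end{equation}
\end{thm}

The edge set may be dense in $\partial\Omega$, and $\mathsf H$ may be singular. In two cases the coefficient takes a more familiar form. We write $B_s$ for the ball of radius $s$ about the origin.

\begin{cor}\label{cor}
\begin{enumerate}[label=(\roman*)]
\item Let $\Omega\subset\R^d$ be any bounded convex domain, and define $\mathcal M(\Omega)$ by Steiner's formula $|\Omega+B_s|=|\Omega|+s|\partial\Omega|+\frac12s^2\mathcal M(\Omega)+O(s^3)$. Then \eqref{three} holds with
\[
A(\Omega)=\frac13\,\mathcal M(\Omega)+\int_\Sigma\frac{(\pi-\gamma)^2}{6\gamma}\,d\Ha^{d-2}.
\]
\item Let $\Omega\subset\R^2$ have BV normal, $N$ holes, and a finite or countable set of corners with angles $\gamma_i$. Then
\[
Z_\Omega(t)=\frac{|\Omega|}{4\pi t}+\sigma\frac{|\partial\Omega|}{8\sqrt{\pi t}}+\frac{1-N}6+\sum_i\frac{(\pi-\gamma_i)^2}{24\pi\gamma_i}+o(1).
\]
\end{enumerate}
\end{cor}

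\begin{rem}
By (ii), Kac's constant $1/6$ is correct for a convex planar domain exactly when the boundary is $C^1$. Thus either spectrum decides whether a convex planar domain has a corner. For piecewise smooth domains, results of this kind are in \cite{LR16,NRS19}.
\end{rem}

Our second result gives the uniform estimate of \cite{FL26} its optimal power of $t$.

\begin{thm}\label{uniform}
There is a constant $C_d$ such that, for every bounded convex domain $\Omega\subset\R^d$ with inradius $R$, both boundary conditions and all $t>0$,
\[
\Big|(4\pi t)^{d/2}Z_\Omega(t)-|\Omega|-\sigma\frac{\sqrt{\pi t}}2|\partial\Omega|\Big|\le C_d\,|\partial\Omega|\sqrt t\,\Big(\frac{\sqrt t}R+\Big(\frac{\sqrt t}R\Big)^{d-1}\Big).
\]
\end{thm}

The order $t$ as $t\downarrow0$ cannot be improved for any convex domain, since $A(\Omega)>0$ by Corollary \ref{cor}(i).

Our starting point is the method of Farrington and Gittins \cite{FG22} for the heat content in a reflecting polygon, which builds on \cite{vdBS90}. They cut the domain into pieces and compute each piece in a plane, a half-plane or a wedge. They justify the replacement by stopping Brownian motion when it leaves a ball, which requires no domain monotonicity. In our setting $\Omega$ need not agree with a model on any ball about a boundary point. We therefore take pieces of width $\sqrt t$ and let the radius of the ball depend on the piece. If the rescaled curvature near the piece has mass $\eps$, the radius is a multiple of $\sqrt{t\log(1/\eps)}$. The model is then a compact perturbation of a half-space, and we show that its contribution is linear in the curvature up to $O(\eps^{1+\alpha})$ for some $\alpha>0$. After summation, errors of this size are visible only at the edges, where the wedge model applies. That superlinear difference quotients of a BV function detect only its jumps is a known principle, see \cite{Po18}.

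\textbf{Outline of the paper:} In Section 2 we deduce Theorem \ref{main} from four statements about a single piece. Section 3 contains the explicit calculations for the wedge and the half-space. In Section 4 we estimate the errors made in passing to these models. Theorem \ref{uniform} is proved in Appendix A and Corollary \ref{cor} in Appendix B.

\section{Proof of Theorem \ref{main}}

For a Lipschitz domain $U$, possibly unbounded, and a smooth function $\varphi$ we set
\begin{align*}
u_U(t;x)&:=(4\pi t)^{d/2}p_U(t;x,x)-1,\\
E_U(t;\varphi)&:=\int_U\varphi\,u_U(t;\cdot)\,dx-\sigma\int_{\partial U}\Big(\frac{\sqrt{\pi t}}2\,\varphi+\frac t2\,\partial_\nu\varphi\Big)d\Ha^{d-1}.
\end{align*}
In a half-space, $u_U=\sigma e^{-s^2/t}$, where $s$ is the distance to the boundary. We shall prove that for every $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{local}
\lim_{t\downarrow0}\frac{E_\Omega(t;\varphi)}t=\frac13\int\varphi\,d\mathsf H+\int_\Sigma\varphi\,\frac{\pi^2-\gamma^2}{6\gamma}\,d\Ha^{d-2}.
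\end{equation}
Theorem \ref{main} is the case where $\varphi=1$ near $\overline\Omega$.

If $U=\Omega_f$ and the test function $\psi$ depends only on $x'$, then
\begin{equation}\label{Egraph}
E_{\Omega_f}(t;\psi)=\int_{\Omega_f}\psi\,u_{\Omega_f}\,dx-\sigma\frac{\sqrt{\pi t}}2\int\psi\sqrt{1+|\nabla f|^2}\,dx'+\sigma\frac t2\int\nabla\psi\cdot\nabla f\,dx' .
\end{equation}
We use this as the definition for Lipschitz $\psi$ with compact support in $\R^{d-1}$. Fix a smooth radial function $\chi\ge0$ on $\R^{d-1}$, supported in $B_1$, with $\int\chi=1$. Define
\[
J(f):=E_{\Omega_f}(1;\chi),\qquad \xi(f):=\int\chi\,\nabla f\,dy,\qquad \eps(f):=\int e^{-|y|}\,|D^2f|(dy),
\]
and $u_f(x',h):=u_{\Omega_f}(1;(x',f(x')+h))$ for $h>0$. These quantities are unchanged when a constant is added to $f$, and $J$ vanishes on affine functions. The following theorem is proved in Sections 3 and 4.

\begin{thm}\label{pieces}
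Let all the graph functions below be $M$-Lipschitz, and put $\alpha=1/(2d)$. The constants $C,c>0$ depend only on $d$ and $M$.
\begin{enumerate}[label=(\roman*)]
\item We have $|u_f(x',h)|\le Ce^{-ch^2}$. If $\Omega$ coincides with $\Omega_f$ near the support of $\varphi\in C_c^\infty(\R^d)$, then $E_\Omega(t;\varphi)-E_{\Omega_f}(t;\varphi)$ is exponentially small as $t\downarrow0$. If the support misses $\partial\Omega$, then $E_\Omega(t;\varphi)$ is exponentially small.
\item If $\nabla f_n\to\nabla f$ in $L^1_{\rm loc}$, then $u_{f_n}\to u_f$ pointwise and $J(f_n)\to J(f)$.
\item There are matrix-valued functions $k_\xi(y)$, continuous in $(\xi,y)$, with $|k_\xi(y)|\le Ce^{-c|y|^2}$ and $\int k_\xi\,dy=\frac13m(\xi)$, such that whenever $D^2f$ is a measure and $\eps(f)<\infty$,
\[
\Big|J(f)-\int k_{\xi(f)}:D^2f\Big|\le C\min\{\eps(f),\eps(f)^{1+\alpha}\}.
\]
\item Let $w$ be continuous, with $w(y)=\xi^\pm\cdot y$ for $\pm y\cdot e>0$. Let $\gamma$ be the angle of the wedge $\Omega_w$, and let $\lambda$ be the Jacobian of $y\mapsto(y,w(y))$ on $e^\perp$. Then
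\[
\int_\R J\big(w(se+\cdot)\big)\,ds=\lambda\,\frac{\pi^2-\gamma^2}{6\gamma}.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of \eqref{local}]
By a partition of unity and (i), we may replace $\Omega$ by $\Omega_f$, where $|D^2f|$ is a finite measure. Put
\[
r=\sqrt t,\qquad f_{a,r}(y)=\frac{f(a+ry)-f(a)}r,\qquad \psi(a)=\varphi(a,f(a)).
\]

\emph{Step 1: cutting into pieces.} On the graph we have $\partial_\nu\varphi\,d\Ha^{d-1}=\big((1+|\nabla f|^2)\partial_d\varphi-\nabla\psi\cdot\nabla f\big)da$. By scaling, $t^{-1}(E_{\Omega_f}(t;\varphi)-E_{\Omega_f}(t;\psi))$ therefore equals
\[
\int\!\!\int_0^\infty\frac{\varphi(a,f(a)+rh)-\psi(a)}r\,u_{f_{a,r}}(0,h)\,dh\,da-\frac\sigma2\int(1+|\nabla f|^2)\,\partial_d\varphi(a,f(a))\,da .
\]
At each Lebesgue point $a$ of $\nabla f$, (ii) gives $u_{f_{a,r}}(0,h)\to\sigma\exp(-h^2/(1+|\nabla f(a)|^2))$. The displayed expression thus tends to $0$, by (i) and dominated convergence.

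Let $\chi_r=r^{1-d}\chi(\cdot/r)$ and $\psi_r=\psi-\psi*\chi_r$. Since $\psi\in W^{1,1}$ and $\chi$ is even, $\|\psi_r\|_1=o(r)$ and $\|\nabla\psi_r\|_1=o(1)$. By (i) and \eqref{Egraph},
\[
|E_{\Omega_f}(t;\psi_r)|\le Cr\|\psi_r\|_1+Cr^2\|\nabla\psi_r\|_1=o(t).
\]
Scaling also gives $E_{\Omega_f}(t;\chi_r(\cdot-a))=rJ(f_{a,r})$. Hence
\begin{equation}\label{sum}
\frac{E_{\Omega_f}(t;\varphi)}t=\frac1r\int\psi(a)J(f_{a,r})\,da+o(1).
\end{equation}

\emph{Step 2: densities.} For $*\in\{\jp,\df\}$ let $\mu^*=|D^2_*f|$ and
\[
\eps_r^*(a)=r^{2-d}\int e^{-|b-a|/r}\mu^*(db).
\]
Then $\eps(f_{a,r})=\eps_r^\jp(a)+\eps_r^\df(a)$. For bounded $F$, Fubini's theorem gives
\begin{equation}\label{fub}
\frac1r\int F(a)\,\eps_r^*(a)\,da=\int\!\!\int e^{-|y|}F(b+ry)\,dy\,\mu^*(db).
\end{equation}

Consider the set on which the upper $(d-2)$-density of $\mu^\df$ exceeds some $\eta>0$. There $\mu^\df\ge\eta\Ha^{d-2}$ by \cite[Thm 2.56]{AFP}. This set has finite $\Ha^{d-2}$ measure, so it is $\mu^\df$-null, and therefore also $\Ha^{d-2}$-null. Consequently
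\begin{equation}\label{dens1}
\eps_r^\df(b+ry)\to0\quad\text{for $|D^2f|$-a.e. $b$ and all $y$}.
\end{equation}
Since $S$ is rectifiable, $r^{2-d}\mu^\jp(b+r\,\cdot)$ converges locally weakly to $|\xi^+-\xi^-|\Ha^{d-2}|_{e^\perp}$ at $\mu^\jp$-a.e.\ $b$, see \cite[Thms 2.83, 3.78]{AFP}. With $\omega(s)=\int_{e^\perp}e^{-|z+se|}d\Ha^{d-2}(z)$, this gives
\begin{equation}\label{dens2}
\eps_r^\jp(b+ry)\to|\xi^+-\xi^-|\,\omega(y\cdot e)\quad\text{for $\mu^\jp$-a.e. $b$ and all $y$}.
\end{equation}
In both limits the tails of the exponential weight are uniformly small, because at the points concerned $\rho^{2-d}\mu^*(b+B_\rho)$ is bounded for $\rho\in(0,\infty)$.

\emph{Step 3: the diffuse contribution.} Let $\xi_r(a)=\xi(f_{a,r})$ and
\[
L_r(a)=r^{2-d}\int k_{\xi_r(a)}\Big(\frac{b-a}r\Big):D^2_\df f(db).
\]
If $\nabla f$ has an approximate limit at $b$, then $\xi_r(b-ry)\to\widetilde\nabla f(b)$ for every $y$. By dominated convergence,
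\begin{equation}\label{diffuse}
\frac1r\int\psi L_r\,da=\int\Big[\int\psi(b-ry)\,k_{\xi_r(b-ry)}(y)\,dy\Big]:D^2_\df f(db)\longrightarrow\frac13\int\varphi\,d\mathsf H .
\end{equation}

\emph{Step 4: the edge contribution.} By (iii), $|J(f_{a,r})-L_r(a)|$ is at most $C\eps_r^\jp+C\eps_r^\df\min\{1,(\eps_r^\df)^\alpha\}$. Truncating at the level $C\eps_r^\jp$, we may write
\[
J(f_{a,r})-L_r(a)=R_r(a)+R_r'(a),\qquad|R_r|\le C\eps_r^\jp,\qquad|R_r'|\le C\eps_r^\df\min\{1,(\eps_r^\df)^\alpha\}.
\]
By \eqref{fub} and \eqref{dens1}, $r^{-1}\int|R_r'|\,da\to0$. If $\mu^\jp=0$, this finishes the proof.

Otherwise $\eps_r^\jp>0$ everywhere, and we apply \eqref{fub} to the bounded function $F=\psi R_r/\eps_r^\jp$. Let $b\in S$ satisfy \eqref{dens1} and \eqref{dens2}, and let $w$ be the blow-up of $f$ at $b$, which is of the form in (iv). Both $L_r(b+ry)$ and $R_r'(b+ry)$ tend to $0$. By (ii), $R_r(b+ry)\to J(w(y+\cdot))$, and this limit depends only on $y\cdot e$. The inner integral in \eqref{fub} thus tends to
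\[
\frac{\psi(b)}{|\xi^+-\xi^-|}\int e^{-|y|}\,\frac{J(w(y+\cdot))}{\omega(y\cdot e)}\,dy=\frac{\psi(b)}{|\xi^+-\xi^-|}\int_\R J(w(se+\cdot))\,ds .
\]
Dominated convergence, (iv) and the area formula now give
\[
\frac1r\int\psi R_r\,da\longrightarrow\int_S\psi\,\lambda\,\frac{\pi^2-\gamma^2}{6\gamma}\,d\Ha^{d-2}=\int_\Sigma\varphi\,\frac{\pi^2-\gamma^2}{6\gamma}\,d\Ha^{d-2}.
\]
Together with \eqref{sum} and \eqref{diffuse}, this proves \eqref{local}.
\end{proof}

The left side of \eqref{local} does not involve a chart, so the sum of the two measures on the right is independent of the charts. So is each of them, since the first vanishes on sets of $\sigma$-finite $\Ha^{d-2}$ measure and the second is carried by such a set.

\section{Model computations of the heat trace}

We denote the free heat kernel by $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. The first model is the planar wedge $W_\gamma=\{(r,\phi):r>0,\ 0<\phi<\gamma\}$. For each of its two sides let $(y_i,s_i)$ be Cartesian coordinates in which that side is $\{y_i>0,\ s_i=0\}$ and $s_i$ increases in the inward direction. On $\R^2$ put
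\[
v_\gamma:=\mathbf 1_{W_\gamma}\,u_{W_\gamma}(1;\cdot)-\sigma\sum_{i=1,2}e^{-s_i^2}\,\mathbf 1_{\{y_i>0,\ s_i>0\}} .
\]
In a ball of radius $c|X|$ about $X\in W_\gamma$, the wedge coincides with a half-plane or with the plane. Lemma \ref{exit} below, whose proof does not use this section, therefore gives $|v_\gamma(X)|\le Ce^{-c|X|^2}$. The next lemma is the classical corner calculation (see \cite{vdBS88,NRS19}), in the form that we need.

\begin{lemma}\label{corner}
For both boundary conditions, $\int_{\R^2}v_\gamma=(\pi^2-\gamma^2)/(6\gamma)$.
\end{lemma}

\begin{proof}
Let $U_\gamma(t;r)=(4\pi t)^{-1}\int_0^\gamma u_{W_\gamma}(t;r,\phi)\,d\phi$. Two quadrants make up a half-plane, so by scaling
\begin{equation}\label{const}
\int_0^\infty(U_\gamma-U_\pi)(t;r)\,r\,dr=\frac1{4\pi}\int v_\gamma\qquad\text{for all }t>0 .
\end{equation}
The integral of the absolute value is also finite and independent of $t$.

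The Laplace transform of $p_{W_\gamma}$ in $t$, at $z>0$, is $\pi^{-2}\int_0^\infty K_{i\theta}(r\sqrt z)K_{i\theta}(r_0\sqrt z)\,\Phi\,d\theta$, where
\[
\Phi=\cosh((\pi-|\phi-\phi_0|)\theta)+\sigma\frac{\sinh\pi\theta}{\sinh\gamma\theta}\cosh((\phi+\phi_0-\gamma)\theta)+\frac{\sinh((\pi-\gamma)\theta)}{\sinh\gamma\theta}\cosh((\phi-\phi_0)\theta);
\]
see \cite[Appendix A]{NRS19} and \cite[\S3]{FG22}. The first term produces the free kernel. On the diagonal, the second term has angular integral $\sigma\theta^{-1}\sinh\pi\theta$, which does not depend on $\gamma$. The third term vanishes for $\gamma=\pi$. Take the Laplace transform of \eqref{const} and use $\int_0^\infty K_{i\theta}(r)^2r\,dr=\pi\theta/(2\sinh\pi\theta)$. This yields
\[
\int v_\gamma=2\gamma\int_0^\infty\theta\,(\coth\gamma\theta-\coth\pi\theta)\,d\theta=2\gamma\cdot\frac{\pi^2}{12}\Big(\frac1{\gamma^2}-\frac1{\pi^2}\Big).\qedhere
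\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pieces}(iv)]
The integral converges absolutely by part (iii), which is proved independently in Section 4. Write $x=X+Y$, where $Y$ lies in the edge of $\Omega_w$ and $X$ in the orthogonal plane. The heat kernel factorises, so $u_{\Omega_w}(1;x)=u_{W_\gamma}(1;X)$. Let $l(X)=X'\cdot e$, and let $\chi_0$ be the one-dimensional marginal of $\chi$. Then $\int\chi(x'-se)\,dY=\lambda\chi_0(l(X)-s)$. Hence
\[
\int_{-T}^TJ(w(se+\cdot))\,ds=\lambda\,E_{W_\gamma}(1;\zeta\circ l),\qquad\zeta:=\mathbf 1_{[-T,T]}*\chi_0,
\]
where $T>1$. Write $l=a_iy_i+b_is_i$. We have $a_i\ne0$, because each face of $\Omega_w$ projects onto a half-space of $\R^{d-1}$. By the definition of $v_\gamma$,
\[
E_{W_\gamma}(1;\zeta\circ l)=\int v_\gamma\,\zeta\circ l+\sigma\sum_i\int_0^\infty e^{-s^2}\!\int_0^\infty\big[\zeta(a_iy+b_is)-\zeta(a_iy)-b_is\,\zeta'(a_iy)\big]dy\,ds .
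\]
The integral over $y$ equals $a_i^{-1}\int_0^{b_is}(1-\zeta)$. This is $O(s)$ and tends to $0$ as $T\to\infty$. The result now follows from Lemma \ref{corner}.
\end{proof}

The second model is the half-space $\HH=\Omega_\ell$, where $\ell$ is affine with gradient $\xi$. For a bounded field $\delta$ of symmetric matrices on $\HH$, put
\[
\dot p[\delta](x):=-\int_0^1\!\!\int_\HH\delta(z)\nabla_zp_\HH(\tau;x,z)\cdot\nabla_zp_\HH(1-\tau;x,z)\,dz\,d\tau .
\]
This is the first-order change of $p_\HH(1;x,x)$ when $\Delta$ is replaced by $\dv(I+\delta)\nabla$. Throughout we write $\vartheta=\tau(1-\tau)$, so that $G_\tau G_{1-\tau}=(4\pi)^{-d/2}G_\vartheta$. The method of images gives $|\nabla_zp_\HH(\tau;x,z)|\le C\tau^{-1/2}G_{2\tau}(x-z)$. Therefore
\begin{equation}\label{dotbound}
|\dot p[\delta]|\le C\int_0^1\vartheta^{-1/2}\,G_{2\vartheta}*|\delta|\;d\tau .
\end{equation}

The following lemma is a form of Hadamard's variational formula. We write $\Psi(x)=\chi(x')$ and let $e_d$ be the last coordinate vector.

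\begin{lemma}\label{hadamard}
There are functions $k_\xi$ with the continuity, decay and integral stated in Theorem \ref{pieces}(iii), smooth in $y$ and with all $y$-derivatives $O(e^{-c|y|^2})$, such that the following holds. Let $g=g(x')$ be Lipschitz with compact support, and let $\delta_g=-(e_d\otimes\nabla g+\nabla g\otimes e_d)$. Then $|\dot p[\delta_g]|\le C\|g\|_\infty e^{-cs^2}$ at distance $s\ge1$ from $\partial\HH$, and
\begin{equation}\label{lin}
(4\pi)^{d/2}\int_\HH\Psi\,\dot p[\delta_g]\,dx-\sigma\int g\,\Big(\frac{\sqrt\pi}2\partial_\nu\Psi+\frac12\Delta\Psi\Big)dx'=\int g\,\dv\dv k_\xi\,dx' .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in\HH$. Regard $a=p_\HH(\tau;x,z)$ and $b=p_\HH(1-\tau;x,z)$ as functions of $(\tau,z)$, and put
\[
T=\partial_da\,\nabla b+\partial_db\,\nabla a-(\nabla a\cdot\nabla b-a\,\partial_\tau b)\,e_d .
\]
Since $\partial_dg=0$, we have $\dot p[\delta_g](x)=\iint\nabla g\cdot T$. The heat equation gives $\dv T=\partial_\tau(a\,\partial_db)$. The integral $\int_\HH g\,a\,\partial_db\,dz$ tends to $\frac12g(x')\,\partial_d[p_\HH(1;x,x)]$ as $\tau\to0$. An integration by parts in $z_d$ shows that it tends to the negative of this as $\tau\to1$. Hence
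\[
\dot p[\delta_g](x)=g(x')\,\partial_d[p_\HH(1;x,x)]-\int_0^1\!\!\int_{\partial\HH}g\,T\cdot\nu\,d\Ha^{d-1}d\tau .
\]

For $z\in\partial\HH$ write $v=x-z=y+s\nu$ with $y\perp\nu$. If $\sigma=-1$, then
\[
-T\cdot\nu=-\nu_d\,\partial_\nu a\,\partial_\nu b=-\nu_d\,\frac{s^2}\vartheta\,G_\tau(v)G_{1-\tau}(v).
\]
If $\sigma=1$, then $a=2G_\tau(v)$ and $b=2G_{1-\tau}(v)$ on $\partial\HH$, and
\[
-T\cdot\nu=\nu_d\Big(\frac{|y|^2}\vartheta-\frac{2d}{1-\tau}+\frac{|v|^2}{(1-\tau)^2}\Big)G_\tau(v)G_{1-\tau}(v).
\]
Averaging over $\tau\leftrightarrow1-\tau$ turns the last bracket into $-s^2/\vartheta+2\Delta G_\vartheta/G_\vartheta$. As $\nu_d\,d\Ha^{d-1}=dz'$, in both cases
\begin{equation}\label{dotp}
(4\pi)^{d/2}\dot p[\delta_g](x)=g\,\partial_du_\HH(1;x)-\int g(z')\int_0^1\frac{s^2}\vartheta G_\vartheta(x-z)\,d\tau\,dz'+(1+\sigma)\Delta\Upsilon(x),
\end{equation}
where $\Upsilon(x)=\int g(z')\int_0^1G_\vartheta(x-z)\,d\tau\,dz'$. This proves the bound for $s\ge1$.

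We have $\partial_\nu\Upsilon\to-\nu_dg$ uniformly as $s\downarrow0$. Indeed, $-\partial_s[(4\pi\vartheta)^{-1/2}e^{-s^2/4\vartheta}]$ is a positive function of $\vartheta>0$ with integral $\frac12$, which concentrates at $\vartheta=0$. Each of the endpoints $\tau=0,1$ thus contributes one half of the limit. Green's formula on $\{s>\eta\}$, with $\eta\downarrow0$, gives
\[
\int_\HH\Psi\,\Delta\Upsilon=\int_\HH\Upsilon\,\Delta\Psi+\int_{\partial\HH}\Upsilon\,\partial_\nu\Psi+\int g\chi\,dx' .
\]
Also $\int_\HH\Psi g\,\partial_du_\HH=-\sigma\int g\chi\,dx'$.

Introduce three probability measures in the variable $v=y+s\nu$:
\[
\Pi_1=\Big(\int_0^1\frac{s^2}\vartheta G_\vartheta\,d\tau\Big)dv\big|_{\{s>0\}},\quad
\Pi_2=\Big(2\int_0^1G_\vartheta\,d\tau\Big)dv\big|_{\{s>0\}},\quad
\Pi_3=\Big(\frac2{\sqrt\pi}\int_0^1G_\vartheta\,d\tau\Big)\Ha^{d-1}\big|_{\{s=0\}} .
\]
Write $\Pi_i\Psi(x)=\int\Psi(x+v)\,\Pi_i(dv)$. By the preceding identities, the left side of \eqref{lin} is $\int g\,\mathcal N\Psi\,dx'$, where
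\[
\mathcal N\Psi=\Big[\Psi+\frac{\sqrt\pi}2\partial_\nu\Psi-\Pi_1\Psi\Big]+\frac12\Delta\Psi+\frac{1+\sigma}2\Big[(\Pi_2-1)\Delta\Psi+\sqrt\pi\,(\Pi_3-1)\partial_\nu\Psi\Big].
\]
Gaussian integration, together with $\int_0^1\sqrt\vartheta\,d\tau=\pi/8$ and $\int_0^1\vartheta\,d\tau=1/6$, gives
\[
\int v\,d\Pi_1=\frac{\sqrt\pi}2\nu,\qquad\int v\otimes v\,d\Pi_1=\frac13(I-\nu\otimes\nu)+\nu\otimes\nu,\qquad\int v\,d\Pi_3=0 .
\]
Apply Taylor's formula with integral remainder, to second order in $\Pi_1\Psi$ and to first order in $\Pi_3\partial_\nu\Psi$. We find that $\mathcal N\Psi(x)=\int D^2\Psi(x+v):\Theta(dv)$ for a matrix-valued measure $\Theta$ with Gaussian tails. The last bracket in $\mathcal N\Psi$ contributes no mass, so
\[
\Theta(\R^d)=-\frac12\int v\otimes v\,d\Pi_1+\frac12I=\frac13(I-\nu\otimes\nu).
\]
Define $k_\xi^{ij}(x')=\int\chi(x'+v')\,\Theta^{ij}(dv)$ for $i,j\le d-1$. Then $\mathcal N\Psi=\dv\dv k_\xi$. The integral of $k_\xi$ is the upper left block of $\Theta(\R^d)$, which is $\frac13m(\xi)$. Finally, $\Theta$ depends on $\xi$ only through a rotation, and this gives the continuity and the uniform decay.
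\end{proof}

\section{Comparisons with the model spaces}

Let $U$ be $\R^d$, a Lipschitz epigraph or a bounded Lipschitz domain. Let $\mathsf A$ be a bounded, uniformly elliptic, measurable field of symmetric matrices on $U$. We consider the form $\int_U\mathsf A\nabla v\cdot\nabla v$ on $H_0^1(U)$ if $\sigma=-1$, and on $H^1(U)$ if $\sigma=1$. Its heat kernel satisfies
\begin{equation}\label{gauss}
0\le p(t;x,y)\le Ct^{-d/2}e^{-c|x-y|^2/t},\qquad0<t\le1,
\end{equation}
see \cite[\S3.2]{D89}. It also satisfies Nash's interior H\"older estimate, with constants controlled by the ellipticity \cite{S88}. For an epigraph, the constants in \eqref{gauss} depend only on $d$, the Lipschitz constant and the ellipticity: flattening the boundary and reflecting reduces this case to $U=\R^d$.

The first lemma is the exit-time comparison of \cite[\S4]{FG22}, stated for the kernels themselves.

\begin{lemma}\label{exit}
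Suppose that $(U_1,\mathsf A_1)$ and $(U_2,\mathsf A_2)$ coincide in $y+B_\rho$, where $y\in U_1$. Then their heat kernels satisfy
\[
|p_1(t;x,y)-p_2(t;x,y)|\le Ct^{-d/2}e^{-c\rho^2/t},\qquad x\in U_1\cap U_2,\ 0<t\le1 .
\]
The constants depend only on $d$ and those in \eqref{gauss}.
\end{lemma}

\begin{proof}
If $\rho^2\le t$ or $|x-y|\ge\rho/2$, use \eqref{gauss}. Otherwise, let $X^i$ be the diffusion with transition density $p_i$, and let $\tau$ be its exit time from $y+B_\rho$. The two diffusions killed at $\tau$ have the same Dirichlet form \cite[\S4.4]{FOT}, and hence the same density $p^\circ$. By the strong Markov property, for almost all $x,z\in U_i\cap(y+B_{\rho/2})$,
\[
0\le p_i(t;x,z)-p^\circ(t;x,z)=\mathbb E_x\big[p_i(t-\tau;X^i_\tau,z);\,\tau<t\big]\le\sup_{s\le t}Cs^{-d/2}e^{-c\rho^2/4s}.
\]
Since $\rho^2>t$, the supremum has the required size. Subtract the estimates for $i=1,2$ and use the continuity of $p_1-p_2$.
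\end{proof}

We also need an energy estimate. Let $P_t$ and $Q_t$ be the semigroups of two coefficient fields $\mathsf A$ and $\mathsf A+\delta$ on the same domain, and let $V_t=Q_t-P_t$. For $v\in L^2$, the function $V_tv$ vanishes at $t=0$ and solves $\partial_tV_tv=\dv(\mathsf A+\delta)\nabla V_tv+\dv\delta\nabla P_tv$ weakly. Testing with $V_tv$ gives
\begin{equation}\label{energy}
\|V_tv\|_2^2+\int_0^t\|\nabla V_sv\|_2^2\,ds\le C\int_0^t\|\delta\nabla P_sv\|_2^2\,ds .
\end{equation}

\begin{proof}[Proof of Theorem \ref{pieces}(i) and (ii)]
Part (i) follows from Lemma \ref{exit}, by comparing $\Omega_f$ with $\R^d$, and $\Omega$ with $\Omega_f$ or $\R^d$.

For (ii), use the volume-preserving map $(x',h)\mapsto(x',f_n(x')+h)$. It transforms the Laplacian of $\Omega_{f_n}$ into an operator $\dv\mathsf A_n\nabla$ on $\{h>0\}$. The fields $\mathsf A_n$ are uniformly bounded and elliptic, and they converge locally in measure to the field belonging to $f$. By \eqref{energy} and dominated convergence, the semigroups converge strongly. The kernels are locally equicontinuous, so they converge pointwise. Then $J(f_n)\to J(f)$ by (i) and \eqref{Egraph}.
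\end{proof}

The next lemma shows that the error in the linear approximation is quadratic in the $L^2$ norm of $\delta$. No smallness in $L^\infty$ is assumed. This matters because a BV normal may have small mean oscillation and large oscillation on the same ball.

\begin{lemma}\label{second}
Let $I+\delta$ be bounded and uniformly elliptic on a half-space $\HH$, and let $q$ be its heat kernel. Suppose that $\delta$ vanishes outside a ball of radius $K\ge1$. Let $\psi$ be a Lipschitz function on $\overline\HH$ with compact support. Then
\[
\Big|\int_\HH\psi(x)\big(q(1;x,x)-p_\HH(1;x,x)-\dot p[\delta](x)\big)dx\Big|\le CK^d\|\delta\|_2^2,
\]
where $C$ depends only on $d$, the ellipticity and $\|\psi\|_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
We use $P_t,Q_t,V_t$ as above, with $\mathsf A=I$. The semigroup property gives
\begin{equation}\label{double}
V_{2t}=V_tP_t+P_tV_t+V_t^2 .
\end{equation}
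We first claim the Hilbert--Schmidt bound
\begin{equation}\label{HS}
\|V_{1/2}\|_\HS\le CK^{d/2}\|\delta\|_2 .
\end{equation}
For fixed $t\le1$, \eqref{gauss} and Lemma \ref{exit} bound $|V_t(x,y)|$ both by $C_te^{-c|x-y|^2}$ and by $C_te^{-c\dist(y,\operatorname{supp}\delta)^2}$. Hence $\|V_t\|_\HS\le C_tK^{d/2}$, and we may assume that $0<\|\delta\|_2\le1$.

Apply \eqref{energy} to the images under $P_\eta$ of an orthonormal basis, and sum. Since $\int|\nabla_zp_\HH(s;z,y)|^2dy\le Cs^{-1-d/2}$, we get
\begin{equation}\label{smooth}
\|V_tP_\eta\|_\HS^2\le C\int_0^t\|\delta\nabla P_{s+\eta}\|_\HS^2\,ds\le C\eta^{-d/2}\|\delta\|_2^2 .
\end{equation}
In operator norm, the spectral theorem gives
\[
\|V_t(1-P_\eta)\|=\|(1-P_\eta)V_t\|\le\sqrt\eta\,\|\nabla V_t\|\le C\sqrt{\eta/t}.
\]
Choosing $\eta=\|\delta\|_2^{4/(d+2)}$, we obtain $\|V_t\|\le C_t\|\delta\|_2^{2/(d+2)}$. By \eqref{double}, and \eqref{smooth} with $\eta=t$,
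\[
\|V_{2t}\|_\HS\le C_t\|\delta\|_2+C_t\|\delta\|_2^{2/(d+2)}\|V_t\|_\HS .
\]
Iterate this $d$ times, starting from $t=2^{-d-1}$. Since $2d/(d+2)\ge1$, \eqref{HS} follows.

Now take $t=1/2$ in \eqref{double} and integrate the diagonal against $\psi$. The term $V_{1/2}^2$ contributes at most $\|\psi\|_\infty\|V_{1/2}\|_\HS^2$. With $v_y=p_\HH(1/4;\cdot,y)$, each of the other two terms contributes $\int_\HH\langle V_{1/2}v_y,\psi v_y\rangle\,dy$. By Duhamel's formula,
\begin{equation}\label{duh}
\langle V_{1/2}v_y,\psi v_y\rangle=-\int_0^{1/2}\big\langle\delta\nabla P_sv_y,\nabla Q_{1/2-s}(\psi v_y)\big\rangle\,ds .
\end{equation}
Extend $v_y$ and $\psi v_y$ across $\partial\HH$, evenly if $\sigma=1$ and oddly if $\sigma=-1$. The extensions are Lipschitz, with gradients bounded by Gaussians centred at $y$ and at its mirror image. Therefore
\[
|\nabla P_sv_y(z)|+|\nabla P_s(\psi v_y)(z)|\le Ce^{-c|z-y|^2},\qquad z\in\HH,\ 0<s\le1 .
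\]
By the Cauchy--Schwarz inequality and \eqref{energy}, replacing $Q$ by $P$ in \eqref{duh} causes an error of at most $C\int|\delta(z)|^2e^{-c|z-y|^2}dz$. The integral of this over $y$ is $O(\|\delta\|_2^2)$. After the replacement, the integral of \eqref{duh} over $y$ is
\[
-\int_\HH\psi(x)\int_0^{1/2}\!\!\int_\HH\delta(z)\nabla_zp_\HH(\tfrac12+s;x,z)\cdot\nabla_zp_\HH(\tfrac12-s;x,z)\,dz\,ds\,dx=\frac12\int_\HH\psi\,\dot p[\delta]\,dx .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pieces}(iii)]
Take $k_\xi$ from Lemma \ref{hadamard}, and write $\eps=\eps(f)$ and $\xi=\xi(f)$. We always have $|J(f)|\le C$ and $|\int k_\xi:D^2f|\le C\eps$. If $\eps=0$, then $f$ is affine. It is thus enough to consider small $\eps>0$.

Write $f=\ell+g_0$, where $\ell$ is affine with gradient $\xi$ and $\int\chi g_0=0$. Then $\int\chi\nabla g_0=0$ and $|g_0(y)|\le2M(1+|y|)$. Let $K$ be large. Fix a smooth function $\beta$ on $[0,\infty)$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$, and put $g(y)=\beta(|y|/K)g_0(y)$. The Lipschitz constant of $g$ is bounded independently of $K$.

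On $B_{3K}$ we use the Poincar\'e inequality for $g_0$, the boundedness of $\nabla g_0$, and the Sobolev--Poincar\'e inequality for the embedding $BV\subset L^{1+1/d}$. The constants grow at most polynomially in $K$, so
\begin{equation}\label{sob}
\|\nabla g\|_2^2\le CK^C\int_{B_{3K}}|\nabla g_0|^{1+1/d}\le CK^C\big(|D^2f|(B_{3K})\big)^{1+1/d}\le CK^C(e^{3K}\eps)^{1+1/d}.
\end{equation}
Since $f=\ell+g$ on $B_{2K}$, Lemma \ref{exit}, part (i) and the decay of $k_\xi$ give
\begin{equation}\label{trunc}
J(f)=J(\ell+g)+O(e^{-cK^2}),\qquad\int k_\xi:D^2f=\int g\,\dv\dv k_\xi+O(e^{-cK^2}).
\end{equation}

The shear $x\mapsto x+g(x')e_d$ maps $\HH=\Omega_\ell$ onto $\Omega_{\ell+g}$, and preserves volume and $\Psi$. It transforms the Laplacian into $\dv(I+\delta)\nabla$, where
\[
\delta=\delta_g+|\nabla g|^2\,e_d\otimes e_d .
\]
The ellipticity of $I+\delta$ is controlled by $M$. With $h=x_d-\ell(x')$, put $\psi=\Psi\,\beta(h/K)$ and $\delta'=\delta\,\mathbf 1_{\{h<4K\}}$. Then $\delta'$ is supported in a ball of radius $CK$, and $\|\delta'\|_2^2\le CK\|\nabla g\|_2^2$. Let $q$ be the heat kernel of $I+\delta'$.

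By (i), inserting the cutoff $\beta(h/K)$ into the volume term of $J$ costs $O(e^{-cK^2})$. By Lemma \ref{exit}, so does replacing $\delta$ by $\delta'$. Lemma \ref{second} then gives
\begin{align*}
\iint\chi\,(u_{\ell+g}-u_\ell)\,dh\,dx'&=(4\pi)^{d/2}\int_\HH\psi\,\big(q(1;x,x)-p_\HH(1;x,x)\big)dx+O(e^{-cK^2})\\
&=(4\pi)^{d/2}\int_\HH\psi\,\dot p[\delta']\,dx+O\big(K^{d+1}\|\nabla g\|_2^2+e^{-cK^2}\big).
\end{align*}
By \eqref{dotbound}, replacing $\dot p[\delta']$ by $\dot p[\delta_g]$ costs $O(K\|\nabla g\|_2^2+e^{-cK^2})$. By the decay in Lemma \ref{hadamard}, we may then replace $\psi$ by $\Psi$ at a cost of $O(e^{-cK^2})$.

When $\ell$ is replaced by $\ell+g$, the two boundary terms in \eqref{Egraph} change by
\[
-\sigma\int g\,\Big(\frac{\sqrt\pi}2\partial_\nu\Psi+\frac12\Delta\Psi\Big)dx'+O(\|\nabla g\|_2^2),
\]
as one sees by expanding the square root and integrating by parts. Since $J(\ell)=0$, combining these estimates with \eqref{lin}, \eqref{sob} and \eqref{trunc} yields
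\[
\Big|J(f)-\int k_\xi:D^2f\Big|\le CK^C(e^{3K}\eps)^{1+1/d}+Ce^{-cK^2}.
\]
Choose $K$ so that $e^{-cK^2}=\eps^2$. Then $K=O(\sqrt{\log(1/\eps)})$, and the right side is $O(\eps^{1+1/(2d)})$.
\end{proof}

This completes the proofs of Theorems \ref{pieces} and \ref{main}.

\appendix

\section{The uniform bound for convex domains}

The constants in Theorem \ref{pieces} depend on the Lipschitz constant, so Theorem \ref{uniform} needs a separate argument. At each point we compare $\Omega$ with the nearest supporting half-space. In this appendix all constants depend only on $d$.

\begin{proof}[Proof of Theorem \ref{uniform}]
By scaling, let $t=1$. Assume first that $\partial\Omega$ is smooth, and put $P=|\partial\Omega|$. For convex domains, Li and Yau \cite[\S3]{LY86} give the bound
\begin{equation}\label{LY}
p_\Omega(\tau;x,y)\le C\,|\Omega\cap(x+B_{\sqrt\tau})|^{-1}e^{-c|x-y|^2/\tau}
\end{equation}
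for the Neumann kernel, and the Dirichlet kernel is smaller. Let $F\subset\Omega$ be measurable, and cover it by balls of radius $1/2$ centred on a maximal $1/2$-separated subset of $F$. By \eqref{LY}, each ball contributes at most $C$ to the integral of $p_\Omega(1;x,x)$. Hence
\begin{equation}\label{cover}
\int_Fp_\Omega(1;x,x)\,dx\le C|F+B_1| .
\end{equation}

Let $\rho=\dist(\cdot,\partial\Omega)$ on $\Omega$, and $\Omega^s=\{\rho>s\}$. Place the origin at the centre of a largest inscribed ball. Then $\Omega+B_1\subset(1+1/R)\Omega$, and $(1-s/R)\Omega\subset\Omega^s$ for $s<R$. Perimeter is monotone on convex sets, so
\begin{equation}\label{par}
|\Omega+B_1|\le|\Omega|+(1+1/R)^{d-1}P,\qquad0\le P-|\partial\Omega^s|\le(d-1)sP/R;
\end{equation}
compare \cite{L16}. If $R\le2$, the theorem follows from \eqref{cover} with $F=\Omega$, \eqref{par} and $|\Omega|\le RP$.

Let $R>2$. By the coarea formula and \eqref{par}, $\int_\Omega e^{-\rho^2}=\frac{\sqrt\pi}2P+O(P/R)$. It therefore suffices to show that
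\begin{equation}\label{L1}
\int_\Omega\big|u_\Omega(1;x)-\sigma e^{-\rho(x)^2}\big|\,dx\le CP/R .
\end{equation}
Let $F=\{x\in\Omega:\dist(x,\Omega^1)>3\}$. The sets $F+B_1$ and $\Omega^1+B_2$ are disjoint subsets of $\Omega+B_1$. By Steiner's formula and \eqref{par},
\[
|\Omega^1+B_2|\ge|\Omega^1|+2|\partial\Omega^1|\ge|\Omega|+P-CP/R .
\]
Thus $|F+B_1|\le CP/R$, and by \eqref{cover} the set $F$ contributes at most $CP/R$ to \eqref{L1}.

Now let $x\in\Omega\setminus F$ be a point at which $\rho$ is differentiable. By convexity, $|\Omega\cap(x+B_s)|\ge cs^d$ for $s\le1$. So \eqref{LY} gives \eqref{gauss} at this $x$, with constants depending only on $d$. Let $\bar x=x-\rho(x)\nabla\rho(x)$ be the nearest boundary point, and put
\[
x^*=2\bar x-x,\qquad q_\tau(y)=G_\tau(y-x)+\sigma G_\tau(y-x^*).
\]
For $y\in\partial\Omega$, the numbers $\eta=(y-\bar x)\cdot\nabla\rho(x)$ and $\eta'=(\bar x-y)\cdot\nu(y)$ are non-negative. Since $\rho(x)\le|x-y|$ and $\nu(y)=\nabla\rho(y)$,
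\[
\eta+\eta'\le2|x-y|\,|\nabla\rho(x)-\nabla\rho(y)| .
\]
Moreover $|y-x^*|^2-|y-x|^2=4\rho(x)\eta$, so that
\[
0\le G_\tau(y-x)-G_\tau(y-x^*)\le\tau^{-1}\rho(x)\,\eta\,G_\tau(y-x).
\]

By Duhamel's formula, $p_\Omega(1;x,x)-q_1(x)$ is an integral over $(\tau,y)\in(0,1)\times\partial\Omega$. If $\sigma=1$, the integrand is $p_\Omega(1-\tau;x,y)\,\partial_\nu q_\tau(y)$, and
\[
2\tau\,\partial_\nu q_\tau(y)=\eta'\,q_\tau(y)+\rho(x)\,\nabla\rho(x)\cdot\nu(y)\,\big(G_\tau(y-x)-G_\tau(y-x^*)\big).
\]
If $\sigma=-1$, the integrand is $-\partial_\nu p_\Omega(1-\tau;x,y)\,q_\tau(y)$. In that case, comparison with the supporting half-space at $y$ gives $0\le\partial_\nu p_\Omega(s;x,y)\le s^{-1}|x-y|\,G_s(x-y)$. In both cases the integrand is at most $C(\eta+\eta')\vartheta^{-1-d/2}e^{-c|x-y|^2/\vartheta}$ in absolute value. Integrating over $\tau$, we obtain
\begin{equation}\label{point}
\big|u_\Omega(1;x)-\sigma e^{-\rho(x)^2}\big|\le C\int_{\partial\Omega}\kappa(x-y)\,|\nabla\rho(x)-\nabla\rho(y)|\,d\Ha^{d-1}(y),\qquad\kappa(v):=\frac{e^{-c|v|^2}}{|v|^{d-1}} .
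\end{equation}

For a smooth vector field $N$, integration along the rays from $y$ gives
\[
\int_\Omega\kappa(x-y)\,|N(x)-N(y)|\,dx\le C\int_\Omega\kappa(z-y)\,|DN|(dz).
\]
By mollification this also holds for $N=\nabla\rho$, which lies in $BV(\Omega)$ and is smooth near $\partial\Omega$. Since $\rho$ is concave, $|D^2\rho|\le-\Delta\rho$. Testing against functions of $\rho$ shows that $(-\Delta\rho)(\{\rho<s\})=P-|\partial\Omega^s|$ for almost every $s$. Convexity also gives $\Ha^{d-1}(\partial\Omega\cap(z+B_s))\le Cs^{d-1}$, whence
\[
\int_{\partial\Omega}\kappa(z-y)\,d\Ha^{d-1}(y)\le C\int_{\rho(z)}^\infty s^{-1}e^{-c's^2}ds .
\]
The integral of \eqref{point} over $\Omega\setminus F$ is therefore at most
\[
C\int_0^\infty s^{-1}e^{-c's^2}\big(P-|\partial\Omega^s|\big)\,ds\le CP/R .
\]
This proves \eqref{L1}.

Finally, approximate a general convex domain in the Hausdorff metric by smooth convex domains $\Omega_n$. Volume, perimeter and inradius converge. So does every Dirichlet and Neumann eigenvalue, because the $\Omega_n$ are uniformly Lipschitz \cite[\S2.3]{H06}. As $Z_{\Omega_n}(1/2)$ is bounded by \eqref{LY}, it follows that $Z_{\Omega_n}(1)\to Z_\Omega(1)$.
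\end{proof}

\section{The coefficient for convex domains and planar domains}

\begin{proof}[Proof of Corollary \ref{cor}]
We have
\[
\frac{\pi^2-\gamma^2}{6\gamma}=\frac{\pi-\gamma}3+\frac{(\pi-\gamma)^2}{6\gamma}.
\]
It therefore suffices to show that the measure $\mathsf H+(\pi-\gamma)\Ha^{d-2}|_\Sigma$ has total mass $\mathcal M(\Omega)$ in case (i), and $2\pi(1-N)$ in case (ii).

In case (ii), the chain rule for BV functions \cite[Thm 3.96]{AFP} shows that this measure is the derivative of the tangent angle $\arctan f'$. Its mass is the total turning of $\partial\Omega$, which is $2\pi(1-N)$.

In case (i), $\mathcal M(\Omega)$ is the mass of the curvature measure of $\overline\Omega$ that equals $H\,d\Ha^{d-1}$ on smooth parts of the boundary. This measure is locally determined, and it is weakly continuous under Hausdorff convergence of convex bodies \cite[\S4.2]{Sch14}. In a chart it is thus the weak limit of the mean curvature measures of the graphs of $f*\chi_r$. With the notation of Section 2, their integrals against a continuous function $\psi$ supported in the chart are
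\[
\int\psi\,m(\xi_r):D^2(f*\chi_r)\,da=\int\Big[\int\chi(y)\,\psi(b-ry)\,m(\xi_r(b-ry))\,dy\Big]:D^2f(db).
\]
As in \eqref{diffuse}, the contribution of $D^2_\df f$ converges to the integral of $\psi$ against $\mathsf H$. At $b\in S$, with blow-up $w$, the bracket tends to $\psi(b)\int\chi\,m(\nabla w*\chi)\,dy$. By the same identity applied to $w$, the scalar product of this last integral with $(\xi^+-\xi^-)\otimes e$ is the total mean curvature of the graph of $w*\chi$, per unit measure of $e^\perp$. That graph is a cylinder over a convex curve which turns through the angle $\pi-\gamma$, so the value is $\lambda(\pi-\gamma)$. Dominated convergence and the area formula identify the limit measure as $\mathsf H+(\pi-\gamma)\Ha^{d-2}|_\Sigma$.
\end{proof}

\end{document}
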